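# Generic Plateau laws and non-conical Almgren-minimizing sets in $\mathbb R^4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for a generic smooth weight, three-dimensional soap films of least weighted area in $\mathbb R^4$ have only the singularities of the regular simplex cones. We also construct entire Almgren-minimizers in $\mathbb R^4$, of dimensions two and three, which are not cones. This determines all dimensions in which every entire Almgren-minimizer is a cone.

## 1. Introduction

Plateau's laws say that a soap film in $\mathbb R^3$ looks, near each point, like a plane, a triple junction or a tetrahedral cone. Taylor [Tay76] proved them for the minimizing sets of Almgren [Alm76]. Recently Caselli and Lihn [CL26] showed that a tetrahedral point survives every small perturbation. They deduced that the three cones are the only entire minimizers in $\mathbb R^3$.

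In $\mathbb R^4$ the corresponding laws are not known; see [SM96]. Besides the products of Taylor's cones with a line, two minimizing hypercones are known. They are the cones over the $2$-skeleta of the regular simplex [LM94] and of the hypercube [Bra91]. There are no other piecewise linear ones [Val24], but cones with curved faces have not been excluded. The structure theorem of Colombo, Edelen and Spolaor [CES22] stops at the points modelled on the three products.

In this work we obtain Plateau's laws in $\mathbb R^4$ for a generic weight, without classifying the cones. We show that all singularities other than the simplex cones, flat or curved, disappear under an arbitrarily small smooth change of the surface tension.

Let $a_1,\dots,a_n\in\mathbb R^4$, with $2\le n\le5$, be at mutual distance one. The set of $y$ for which $\max_i a_i\cdot y$ is attained at least twice is a *simplex cone*. For $n=2,3,4,5$ we call it $P,Y,T,S$. The first three are Taylor's cones times a line, and $S$ is the cone over the $2$-skeleton of a regular $4$-simplex.

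A *weight* is a smooth function $w:\mathbb R^4\to(0,\infty)$ with $\log w$ bounded. Weights form a Baire space under uniform convergence of $\log w$ together with local uniform convergence of all derivatives. We write
$$\mathcal A_w(E)=\int_Ew\,d\mathcal H^3,$$
which is the area in the conformal metric $w^{2/3}|dy|^2$. Sets that are Almgren-minimizing for $\mathcal A_w$ are called *$w$-minimal* (Definition 2.1).

**Theorem 1.1.** *Let $\mathcal C$ be any family of Borel subsets of $\mathbb R^4$ of finite $\mathcal H^3$ measure. There is a residual set of weights $w$ with the following property. Suppose that $E$ minimizes $\mathcal A_w$ in $\mathcal C$ and is $w$-minimal in an open set $U$. Then at every $p\in E\cap U$ the tangent cone of $E$ is unique and congruent to $P$, $Y$, $T$ or $S$. Moreover, a neighborhood of $p$ in $E$ is the image of a neighborhood of the vertex of this cone under a bi-Lipschitz map which is $C^1$ on each closed face.*

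If $\mathcal C$ consists of closed sets and is stable under deformations supported away from a wire $\Gamma$, then every minimizer is $w$-minimal in $\mathbb R^4\setminus\Gamma$ after removal of a null set. Null modifications can be added to $\mathcal C$ without changing any area. So the theorem covers every formulation of Plateau's problem that is invariant under deformations, and it requires no regularity of $\Gamma$. It also covers minimizing partitions. The hypercube cone shows that genericity is necessary. We make no claim at points of $\Gamma$, and we do not treat volume constraints.

*Entire minimizers.* Whether entire Almgren-minimizers must be cones has been studied in [Dav09, Lia14, Lia16, CL26]. The answer is yes for one-dimensional sets [Dav09, Theorem 10.1] and for surfaces in $\mathbb R^3$ [CL26, Theorem 1.2]. It is no for hypersurfaces in $\mathbb R^8$ [BDG69, HS85]. We settle all remaining cases.

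**Theorem 1.2.** *Let $1\le d<N$. Every nonempty, reduced, $d$-dimensional Almgren-minimal set in $\mathbb R^N$ is a cone if and only if $d=1$ or $N=3$.*

Thus the classification in [CL26] cannot be extended to higher dimension or to higher codimension.

*Earlier work on generic regularity.* Isolated singularities of area-minimizing hypersurfaces were perturbed away by Hardt and Simon [HS85] and by Smale [Sma93]. Their arguments use the maximum principle, which fails for films with junctions. For cones with smooth links, non-persistence has been derived from slowly growing Jacobi fields in [LW22, CLW24, MNP25], and we borrow this idea. Here the links are singular, and the film is uncontrolled away from the point under study, so we need a local argument.

### 1.1. Outline of the proof

Suppose that a singularity modelled on a cone $C$ persists for an open set of weights. If $C$ is not a simplex cone, its link has a mode with nonpositive eigenvalue which is orthogonal to the translations (Lemma 3.1). This follows from the locally constant test functions used by Wang [Wan22].

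We apply a force in the direction of this mode, at a very small scale around the singular point. Persistence prevents the mode from appearing inside that scale. As a result the film must move *against* the force (Lemma 3.2), which a minimizer never does.

To justify this linear picture we must bound the influence of the rest of the film. We select a weight at which minimizers vary in a Lipschitz way in a weak norm. Lemma 3.3 turns this into a pointwise estimate down to the vertex.

Two analytic tools, a Schauder estimate and the uniqueness of tangent cones, are proved in the Appendix by adapting arguments of Simon [Sim83, Sim97].

## 2. Preliminaries

**Definition 2.1.** Let $U\subset\mathbb R^N$ be open. Suppose that $\mathcal H^d\llcorner E$ is locally finite in $U$, and that its support in $U$ is $E\cap U$. We say that $E$ is *$w$-minimal* in $U$ if
$$\int_{E\cap B}w\,d\mathcal H^d\le\int_{f(E\cap B)}w\,d\mathcal H^d$$
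for every open ball $B\Subset U$ and every Lipschitz map $f:B\to B$ equal to the identity outside a compact subset of $B$. When $w\equiv1$ we say that $E$ is *minimal*.

Except in Section 4 we take $d=3$ and $N=4$. We write $\theta(C)=\mathcal H^d(C\cap B_1)$ for the density of a cone with vertex $0$.

A $w$-minimal set is almost minimal in the sense of [Dav09], and hence rectifiable. Its generalized mean curvature is locally bounded. It therefore satisfies the monotonicity formula and is smooth near almost every point [All72]. If $w_j\to1$ in $C^1_{\rm loc}$, local Hausdorff limits of $w_j$-minimal sets are minimal, and the area measures converge [Dav09, Lemmas 3.3, 3.12 and 4.7]. In particular, blow-ups are minimal cones.

*Separation.* The regularity theory of [CES22] assumes that the film is a union of boundaries. We verify this as in [CL26, Proposition 3.2], by using a curve that joins the two sides of the film to build a competitor.

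**Lemma 2.2.** *Let $E$ be $w$-minimal in $U$, let $B\Subset U$ be a ball, and let $x\in B$ be a smooth point of $E$. Then the two sides of $E$ at $x$ lie in different components of $B\setminus E$.*

*Proof.* Otherwise a smooth embedded loop in $B$ meets $E$ only at $x$, and transversally. Loops in dimension four are unknotted. So we can identify $B$ diffeomorphically with $\mathbb R^2\times\mathbb R^2\ni(\xi,\eta)$ in such a way that $x=0$, $E=\{\xi_2=0\}$ near $0$, and the loop is $\partial\Delta\times\{0\}$. Here $\Delta$ is compact, convex, and equal to $\{\xi_1\ge0\}$ near $0$.

Fix a small cube $D=\{\xi_2=0,\ |\xi_1|,|\eta_1|,|\eta_2|\le\rho\}\subset E$, and put $b=(\rho,0)\in\mathbb R^2$. For small $\delta$ let
$$N=\{(\xi,\eta)\in E:\ \xi\in\Delta,\ |\eta|\le3\delta\}\setminus\operatorname{int}D .$$
Its relative boundary in $E\setminus\operatorname{int}D$ lies in $\{|\eta|=3\delta\}$, and $N\cap D=\{b\}\times\overline B_{3\delta}$. On $N$ define
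$$f(\xi,\eta)=\begin{cases}\big(\xi,\ 3(|\eta|-2\delta)\eta/|\eta|\big),&2\delta\le|\eta|\le3\delta,\\ \big(b+(|\eta|/\delta-1)(\xi-b),\ 0\big),&\delta\le|\eta|\le2\delta,\\ \omega(\eta),&|\eta|\le\delta.\end{cases}$$
Here $\omega:\overline B_\delta\to\partial D$ is Lipschitz, equals $(b,0)$ on $\partial B_\delta$, and has degree $-1$ when $\{b\}\times B_\delta$ is oriented as part of $\partial D$. Put $f=\mathrm{id}$ on $E\setminus(N\cup D)$.

Then $f$ maps the sphere $\partial D$ to itself with degree $0$. So it extends to a Lipschitz map $D\to\partial D$, and then to a compactly supported Lipschitz deformation of the whole space.

The images of $D$ and of $N\cap\{|\eta|\le2\delta\}$ are two-dimensional. The rest of $f(N)$ has measure at most $27\mathcal H^3(N)$, which tends to $0$ with $\delta$. All these sets lie in a fixed compact set. We have thus removed $D$ at arbitrarily small cost, contradicting minimality. ∎

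*Regularity away from the vertex.* Let $C\subset\mathbb R^4$ be a nonempty minimal cone. Constants $c$ may depend on $C$.

**Lemma 2.3.** *There is $\beta\in(0,1)$ such that $C\setminus\{0\}$ is locally the image of $P$, $Y$ or $T$ under a homeomorphism which is a $C^{1,\beta}$ diffeomorphism on each closed face.*

*Suppose that $E_j$ is $w_j$-minimal in $B_j$, that $w_j\to1$ in $C^1_{\rm loc}$, and that $E_j\to C$. Then, on compact subsets of $\mathbb R^4\setminus\{0\}$, the sets $E_j$ eventually have the same structure, and their closed strata converge in $C^{1,\beta}$ to those of $C$.*

*Proof.* A minimal cone invariant along a line is $P$, $Y$ or $T$, by [Dav09, Proposition 8.3] and [Tay76]. This applies to the tangent cones of $C$ away from $0$.

Consider an integral varifold with small bounded mean curvature which is close in $B_1$ to one of these three cones, taken with multiplicity one. In $B_{1/2}$ it is a $C^{1,\beta}$ perturbation of that cone, with uniform estimates. This is [All72] for $P$, [Sim93] for $Y$ (see also [CES22]), and [CES22, Theorem 3.5] for $T$. The last result assumes that the varifold is carried by a countable union of integral cycles. By Lemma 2.2, the boundaries of the complementary components are such cycles.

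Apply these theorems to $C$ and $E_j$ in small balls, and decrease $\beta$. ∎

Let $\Sigma=C\cap\mathbb S^3$, and let $V_1,\dots,V_n$ be the components of $\mathbb S^3\setminus\Sigma$. For $|I|\ge2$ put $\Sigma_I=\bigcap_{i\in I}\overline V_i$. By Lemma 2.2, the local chambers at any point belong to different $V_i$. Hence $\Sigma_I$ is a compact $C^{1,\beta}$ manifold with corners, of dimension $4-|I|$. For $|I|=2,3,4$ we speak of faces, edges and vertices. Let $\nu=\nu_{ij}$ be the unit normal of $\Sigma_{ij}$ pointing into $V_j$.

*Jacobi fields.* The faces are smooth up to the open edges, with estimates [KNS78]. At distance $\rho$ from the vertices, the cone rescaled by $1/\rho$ is $O(\rho^\beta)$-close in $C^1$ to a flat model and is bounded in $C^3$. By interpolation, the second fundamental form $A$ of the faces and the curvature vector $\mathbf k$ of the edges are $O(\rho^{\beta/2-1})$.

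Consider tuples $f=(f_{ij})$ with $f_{ij}=-f_{ji}\in H^1(\Sigma_{ij})$ and $f_{ij}+f_{jl}+f_{li}=0$ on $\Sigma_{ijl}$. Let $\mathbf n_{ij}$ be the outer conormal of $\Sigma_{ij}$, and put
$$Q(f)=\sum_{i<j}\Big(\int_{\Sigma_{ij}}\big(|\nabla f_{ij}|^2-|A|^2f_{ij}^2\big)-\int_{\partial\Sigma_{ij}}\mathbf k\cdot\mathbf n_{ij}\,f_{ij}^2\Big).$$
The functions $|A|^2$ and $|\mathbf k|$ are integrable to a power greater than one, so the lower-order terms are compact on $H^1$. Thus $Q$ has eigenvalues $\lambda_l\to\infty$ and an $L^2$-orthonormal basis of eigenfunctions $\Xi_l$.

For $z:C\to\mathbb R^4$ let $\mathcal J(Dz)$ be its Jacobian. The second variation of $C$ is
$$q(Z,\varphi)=\int_C\mathcal J''(D\,\mathrm{id})(DZ,D\varphi).$$
Vector fields on $C$ are always continuous across the junctions. *Test fields* are Lipschitz and compactly supported in $C\setminus\{0\}$. We shall consider the equation
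$$q(Z,\varphi)=-\int_Ch\,\nu\cdot\varphi\qquad\text{for all test fields }\varphi,\tag{2.1}$$
where $Z$ is $C^1$ on each closed face of $C\setminus\{0\}$.

Put $f=\nu\cdot Z$ and $\tilde f=\nu\cdot\varphi$. If $\varphi$ vanishes near the tetrahedral rays, the second variation formula for triple junctions [HMRR02, Wan22] reads
$$q(Z,\varphi)=\int_0^\infty\big(r^2\langle\partial_rf,\partial_r\tilde f\rangle_{L^2(\Sigma)}+Q(f,\tilde f)\big)\,dr.$$
Points have zero capacity in $\Sigma$, so such $\tilde f$ are dense in $H^1$. Hence (2.1) implies that the coefficients $f_l(r)$ and $h_l(r)$ in the basis $\Xi_l$ satisfy
$$(r^2f_l')'-\lambda_lf_l=r^2h_l.\tag{2.2}$$
Taking $Z$ constant shows that the *translations* $e\cdot\nu$, $e\in\mathbb R^4$, lie in the kernel of $Q$.

Call $\gamma>0$ *admissible* for $C$ if $\gamma(\gamma+1)$ is not an eigenvalue of $Q$.

**Lemma 2.4.** *Let $\gamma$ be admissible, and let $h\in L^2(C)$ be supported in $\{1\le|y|\le2\}$. Each equation (2.2) has exactly one solution which is $O(r^\gamma)$ on $(0,\infty)$. If $\lambda_l<\gamma(\gamma+1)$, this solution vanishes for $r\le1$. The quadratic form*
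$$\mathcal Q(h)=\sum_l\int h_lf_l\,r^2\,dr$$
*is continuous on $L^2$. In particular, a solution of (2.1) with $h=0$ and $|Z|\le c|y|^\gamma$ has $\nu\cdot Z=0$.*

*Proof.* The homogeneous solutions are spanned by $r^{\gamma_\pm}$, where $\gamma_\pm(\gamma_\pm+1)=\lambda_l$, with a logarithm for a double root. No nonzero one is $O(r^\gamma)$ at both ends. This gives uniqueness.

For the finitely many $l$ with $\lambda_l<\gamma(\gamma+1)$, solve with zero Cauchy data at $r=1$. For the others, integrate $r'^2h_l(r')$ against the kernel
$$-\frac{\min(r,r')^{\gamma_+}\max(r,r')^{\gamma_-}}{\gamma_+-\gamma_-}.$$
This kernel is bounded by $1$ on $[1,2]^2$, which gives continuity. ∎

*Graphs over a cone.* Fix $\alpha\in(0,\beta)$ such that $1+\alpha$ is admissible for $P$, $Y$ and $T$. Hölder norms are taken face by face.

For each $I$ fix a linear operator $R_I$ extending functions from $\partial\Sigma_I$ to $\Sigma_I$. In a boundary chart take $v(x_1,0)$, in a corner chart take $v(x_1,0)+v(0,x_2)-v(0,0)$, and patch with a partition of unity. If $\partial\Sigma_I=\emptyset$, put $R_I=0$. These operators are bounded in $C^0$, $C^1$ and $C^{1,\alpha}$, also when there is an extra variable.

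Fix $i\in I$, and let $W_I$ be the bundle over $\Sigma_I$ spanned by close smooth approximations of the normals $\nu_{ij}$, $j\in I\setminus\{i\}$. Define
$$\mathcal X=\{v\in C^{1,\alpha}(\Sigma;\mathbb R^4):\ v-R_Iv\in W_I\text{ on }\Sigma_I\text{ for every }I\}.$$
The sections $v-R_Iv$ vanish on $\partial\Sigma_I$, are otherwise arbitrary, and determine $v$.

A vector in $W_I$ is determined by its products with the $\nu_{ij}$, $i,j\in I$. So if $u(\cdot,s)\in\mathcal X$ for all $s$, induction from vertices to faces gives
$$\sup_\Sigma|u(\cdot,s)|\le c\sup_\Sigma|\nu\cdot u(\cdot,s)|,\qquad\|u\|_{1,\alpha}\le c\big([\nu\cdot Du]_\alpha+\|u\|_1\big).\tag{2.3}$$

Let $J$ be an interval, and let $v(\cdot,s)\in\mathcal X$ for $s\in J$. The *graph* of $v$ is the image of
$$z_v(e^sx)=e^s\frac{x+v(x,s)}{|x+v(x,s)|},\qquad x\in\Sigma,\ s\in J.$$
Let $\|v\|_{1,\alpha,J}$ be the supremum of the $C^{1,\alpha}$ norms of $v$ over subintervals of length at most one, and similarly for other norms. For a function $w$ put
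$$\|w\|_J=\sup_{\log|y|\in J}\ \sum_{i\le2}|y|^i|D^iw(y)|.$$
We call $(v,w)$ an *$\varepsilon$-solution on $J$* if $\|v\|_{1,\alpha,J}\le\varepsilon$, $\|w-1\|_J\le\varepsilon$, and $z=z_v$ satisfies
$$\int_C\big(w(z)\,\mathcal J'(Dz)\cdot D\varphi+\mathcal J(Dz)\,\nabla w(z)\cdot\varphi\big)=0\tag{2.4}$$
for all test fields supported in the corresponding open annulus. Equation (2.4) holds whenever the graph is the part of a $w$-minimal set lying in that annulus.

If $v,v'$ have norm at most $\varepsilon$, then
$$z_{v'}-z_v=e^s(\Pi+O(\varepsilon))(v'-v).\tag{2.5}$$
Here $\Pi$ is the projection onto $x^\perp$, and the error is a matrix of size $O(\varepsilon)$ in $C^{1,\alpha}$.

**Lemma 2.5.** *In the situation of Lemma 2.3, let $J$ be compact. For large $j$, the set $E_j\cap\{\log|y|\in J\}$ is the graph of a function $v_j$, and $\|v_j\|_{1,\alpha,J}\to0$. These functions agree on overlapping intervals, and the construction commutes with dilations.*

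*Proof.* Proceed from vertices to faces. Extend the strata of $C$ and $E_j$ slightly beyond their boundaries, keeping the convergence. The bundle $\Pi W_I$ is complementary to the tangent bundle of the cone over $\Sigma_I$. So the implicit function theorem gives a unique small $\omega(x,s)\in W_I(x)$ such that $v=R_Iv+\omega$ places $z_v(e^sx)$ on the extended stratum of $E_j$.

This $\omega$ tends to $0$ in $C^{1,\alpha}$, and by uniqueness it vanishes on $\partial\Sigma_I$. The resulting map is $C^1$-close to the inclusion and takes boundary onto boundary. It therefore parametrizes the stratum itself. The last assertions follow from uniqueness. ∎

The next two statements are proved in the Appendix. We write $J_\delta$ for the set of points at distance at least $\delta$ from $\mathbb R\setminus J$.

**Lemma 2.6.** *There are $\varepsilon_0,c,n_0>0$ such that any two $\varepsilon_0$-solutions on $J$ satisfy, for $0<\delta\le1$,*
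$$\|v'-v\|_{1,\alpha,J_\delta}\le c\,\delta^{-n_0}\big(\|v'-v\|_{0,J}+\|w'-w\|_J\big).$$

**Proposition 2.7.** *Let $E$ be $w$-minimal near $0$, and let $C$ be a tangent cone of $E$ at $0$. Then, near $0$, the set $E\setminus\{0\}$ is the graph over $C$ of a function $v$ with $\|v\|_{1,\alpha,(-\infty,s]}\to0$ as $s\to-\infty$. Moreover, the densities of three-dimensional minimal cones in $\mathbb R^4$ form a countable set.*

Lemma 2.6 lets us *linearize*, as follows. Take pairs of $\varepsilon_j$-solutions on intervals exhausting $\mathbb R$, with $\varepsilon_j\to0$. Suppose that $(v_j'-v_j)/t_j$ is locally bounded and that $(w_j'-w_j)/t_j\to g$ in $C^2_{\rm loc}(\mathbb R^4\setminus\{0\})$. Then a subsequence of $(v_j'-v_j)/t_j$ converges in $C^1_{\rm loc}$ to some $u$ with $u(\cdot,s)\in\mathcal X$. Since $C$ is stationary,
$$\int_C(\nabla g\cdot\varphi+g\operatorname{div}_C\varphi)=\int_C\partial_\nu g\ \nu\cdot\varphi.\tag{2.6}$$
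Subtracting the two equations (2.4) now shows that $Z=e^s\Pi u$ solves (2.1) with $h=\partial_\nu g$.

We shall also use the standard *absorption lemma*. Suppose that $\phi\ge0$ is bounded on $[a,b]$ and that
$$\phi(\rho)\le\tfrac12\phi(\rho')+A_1(\rho'-\rho)^{-m}+A_2\qquad\text{whenever }a\le\rho<\rho'\le b.$$
Then $\phi(a)\le c_mA_1(b-a)^{-m}+2A_2$. The coefficient of $A_2$ does not depend on $m$.

## 3. Proof of Theorem 1.1

Until the end of Proposition 3.4, $C$ is a minimal cone which is not a simplex cone. Its normals span $\mathbb R^4$. Indeed, if $e\cdot\nu\equiv0$ with $e\ne0$, stationarity makes $C$ invariant in the direction $e$, and then $C$ is $P$, $Y$ or $T$. We fix an admissible $\gamma\in(0,1)$ and put $\sigma=1-\gamma$.

**Lemma 3.1.** *The form $Q$ has an eigenfunction $\Xi$ with eigenvalue $\lambda\le0$ which is orthogonal to all translations.*

*Proof.* Suppose not. Then $Q\ge0$, and its kernel consists of the translations.

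Let $f^i$ be the tuple $f^i_{jl}=\delta_{ij}-\delta_{il}$. On every face $\sum_i(f^i)^2=2$, and along every edge the three conormals sum to zero. Therefore
$$\sum_iQ(f^i)=-2\int_\Sigma|A|^2 .$$
So $A\equiv0$, and each $f^i$ lies in the kernel. Thus $f^i=e_i\cdot\nu$ for some $e_i\in\mathbb R^4$.

The normals are now locally constant on the faces, and they sum to zero around each edge. Since $\mathbb S^3$ is simply connected, there are vectors $a_j$ with $\nu_{jl}=a_l-a_j$ on $\Sigma_{jl}$. The identity $f^i=e_i\cdot\nu$ says that $e_i\cdot a_j+\delta_{ij}$ does not depend on $j$. Hence the $a_j$ are affinely independent.

Consider the function equal to $a_j\cdot y$ on the cone over $V_j$. It is continuous because $\nu\cdot y=0$ on $C$. Its gradient jumps by $\nu$ when a face is crossed in the direction $\nu$, so it is convex. It therefore equals $\max_ja_j\cdot y$, and $C$ is the set where this maximum is attained at least twice.

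By affine independence, any two chambers share a face. So $|a_j-a_l|=1$ for all $j\ne l$, and $C$ is a simplex cone, a contradiction. ∎

**Lemma 3.2.** *There is $g\in C_c^\infty(\{1<|y|<2\})$ with $\int_C\nabla g=0$ such that every solution of (2.1) with $h=\partial_\nu g$ and $|Z|\le c|y|^\gamma$ satisfies*
$$\int_C\partial_\nu g\ \nu\cdot Z>0.$$

*Proof.* Take $h=\zeta(r)\Xi$, where $\zeta\ge0$ is a nonzero bump function supported in a short subinterval of $(1,2)$. By Lemma 2.4, the corresponding solution of (2.2) vanishes to the left of this subinterval. The Cauchy kernel of (2.2) is positive on short intervals. So the solution is positive wherever $\zeta>0$, and $\mathcal Q(h)>0$.

The function $h$ is orthogonal to the translations in $L^2(C\cap\{1<|y|<2\})$. The functions $\partial_\nu g$ are dense in this space. Hence those orthogonal to the translations are dense in the orthogonal complement of the translations. Choose such a $g$ with $\mathcal Q(\partial_\nu g)>0$. By (2.6), $\int_C\nabla g=0$. By Lemma 2.4, the integral in the statement equals $\mathcal Q(\partial_\nu g)$. ∎

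We next compare two films which both stay close to $C$ at all scales. Let $\mu$ be a finite measure on $\overline B_2$. We call $(w,\mu)$ an *$\varepsilon$-pair with center $p$* if:

- $\|w-1\|_{C^3(B_2)}\le\varepsilon$ and $|p|\le\varepsilon$;
- in $B_1(p)$, the measure $\mu$ equals $\mathcal H^3\llcorner(p+\operatorname{graph}v)$, where $(v,w(p+\cdot))$ is an $\varepsilon$-solution on $(-\infty,0]$.

For $k\ge6$ let $\|\cdot\|_{-k}$ be the norm of the dual of the Sobolev space $H^k_0(B_2)$.

**Lemma 3.3.** *There are $\varepsilon_1,c>0$, independent of $k$, with the following property. Let $(w,\mu)$ and $(w',\mu')$ be $\varepsilon$-pairs with $\varepsilon\le\varepsilon_1$, centers $p,p'$ and graph functions $v,v'$. Suppose that*
$$\|(w'-w)(p'+\cdot)\|_{[s-1,s]}\le He^{-\sigma s}\qquad\text{for all }s\le0.$$
*Then*
$$|p'-p|+\sup_{\Sigma\times(-\infty,-1]}e^{\sigma s}|v'-v|\le cH+c_k\|\mu'-\mu\|_{-k}.$$

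*Proof.* Translate so that $p=0$. Put $a=p'$, $u=v'-v$, $z=z_v$, $z'=z_{v'}$ and $W=a+z'-z$. For $R\in[-1,-\frac12]$ let
$$U(R)=\sup_{s\le R}e^{\sigma s}|u|,\qquad V(R)=|a|+U(R).$$
The weights of the two solutions differ on $[s-1,s]$ by at most $H_1e^{-\sigma s}$, where $H_1=H+c|a|$.

*Step 1: growth.* We claim that there is $L$ such that, for small $\varepsilon$,
$$U(R)\le\sup_{R-L\le s\le R}e^{\sigma s}|u|+LH_1.\tag{3.1}$$
Otherwise take counterexamples with $\varepsilon_j\to0$ and $L_j\to\infty$. Since $u_j$ is bounded, the supremum defining $U$ is attained, necessarily at some $s_j<R_j-L_j$.

Translate $s_j$ to $0$, and linearize with $t_j=\sup|u_j(\cdot,s_j)|$. Since $H_1/U\to0$, we have $g=0$. The limit $u$ is nonzero and satisfies $|u|\le e^{-\sigma s}$, so $|Z|\le|y|^\gamma$. Lemma 2.4 gives $\nu\cdot u=0$, and (2.3) gives $u=0$, a contradiction.

*Step 2: reduction to the normal displacement.* For $L'\ge L$ let
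$$N(R)=\sup\{|\nu\cdot W(y)|:\ y\in C,\ R-L'\le\log|y|\le R\}.$$
By (3.1), (2.3) and (2.5), we have $U(R)\le c(N(R)+|a|+H)$. On the sphere $\log|y|=R-L'$ we have $|z'-z|\le ce^{-\gamma L'}U(R)$. Since the normals span $\mathbb R^4$,
$$|a|\le cN(R)+ce^{-\gamma L'}U(R).$$
These constants do not depend on $L'$. Fixing $L'$ large, we obtain
$$V(R)\le c_1(N(R)+H).\tag{3.2}$$

*Step 3: the weak norm.* Let $R<R+\delta\le-\frac12$, and put $V^*=V(R+\delta)+H$. On the annulus $R-L'-1\le\log|y|\le R$, Lemma 2.6 gives
$$\omega:=\sup|W|\le c\min(V^*,\varepsilon),\qquad|DW|\le c\min(\delta^{-n_0}V^*,\varepsilon).$$
Let $\kappa$ be small, assume $c\varepsilon\le\kappa^2$, and put $\tau=\max(\kappa\delta^{n_0},\omega/\kappa)$. Then
$$\tau\le\kappa,\qquad\omega\le\kappa\tau,\qquad\tau|DW|\le c\kappa V^*.\tag{3.3}$$

Let $N(R)$ be attained at a point $y_0$ of some closed face, with normal $\nu_0$. Choose $y_1$ in that face, within $c\tau$ of $y_0$, such that $C\cap B_\tau(y_1)$ lies in the interior of the face and in the annulus. Fix a nonzero radial bump function $\chi\ge0$ supported in $B_{1/2}$, and put
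$$\phi(y)=\nu_0\cdot(y-z(y_1))\ \chi\big((y-z(y_1))/\tau\big).$$
The maps $z-\mathrm{id}$ and $z'-\mathrm{id}$ are $c\varepsilon$-Lipschitz. So only $C\cap B_\tau(y_1)$ contributes to
$$\int\phi\,d(\mu'-\mu)=\int_C\big(\phi(z+W)\mathcal J(Dz')-\phi(z)\mathcal J(Dz)\big).$$
By (3.3), the integrand equals $\nabla\phi(z)\cdot W(y_0)\,\mathcal J(Dz)+O(\kappa V^*)$. Moreover
$$\int_C\nabla\phi(z)\mathcal J(Dz)=\tau^3\big(c_0\nu_0+O(\varepsilon+\tau^\beta)\big),\qquad c_0=\int_{\nu_0^\perp}\chi>0.$$
Since $\|\phi\|_{H^k}\le c_k\tau^{3-k}$, it follows that
$$N(R)\le c\kappa^\beta V^*+c_k(\kappa\delta^{n_0})^{-k}\|\mu'-\mu\|_{-k}.$$
Fix $\kappa$ with $c_1c\kappa^\beta\le\frac12$. The conclusion now follows from (3.2) and the absorption lemma. ∎

We come to the central step. Given $x_0\in\mathbb R^4$ and $\rho,\ell>0$, normalize by the change of variables $y\mapsto x_0+\rho y$ and by dividing all weights by $\ell$. Let $\mathcal B(C,\varepsilon,x_0,\rho,\ell)$ be the set of weights $w$ having a minimizer $E\in\mathcal C$ such that, after this normalization, $(w,\mathcal H^3\llcorner(E\cap\overline B_2))$ is an $\varepsilon$-pair.

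**Proposition 3.4.** *There is $\varepsilon(C)>0$ such that every set $\mathcal B(C,\varepsilon(C),x_0,\rho,\ell)$ is nowhere dense.*

*Proof.* Suppose that, for a sequence $\varepsilon\to0$, one of these sets is dense in a neighborhood of some weight $w_0$. We normalize and omit the index of the sequence. Constants $c$ without subscripts are uniform along it.

*Step 1: choice of a weight.* There are $k\ge6$ and $\eta>0$ such that $w_0+\psi$ lies in this neighborhood whenever $\psi\in C_c^\infty(B_2)$ and $\|\psi\|_{H^k}\le\eta$. Let $\mathcal D$ be the closed ball of radius $\eta$ in $H^k_0(B_2)$, and put
$$m(\psi)=\inf_{E\in\mathcal C}\mathcal A_{w_0+\psi}(E).$$
The weights involved are uniformly bounded above and below. So their minimizers have measure at most some $M$, and the infimum is continuous under uniform convergence of the weight.

Let $\mathcal S$ be the set of $(\psi,\mu)$ such that $\psi\in\mathcal D$, $\mu(\overline B_2)\le M$, $(w_0+\psi,\mu)$ is an $\varepsilon$-pair, and
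$$m(\psi')\le m(\psi)+\int(\psi'-\psi)\,d\mu\qquad\text{for all }\psi'\in\mathcal D.\tag{3.4}$$
By the Rellich and Arzelà–Ascoli theorems, $\mathcal S$ is compact in $C^3\times H^{-k}$.

Every $\psi\in\mathcal D$ occurs in some element of $\mathcal S$. For $\psi\in C_c^\infty(B_2)$, approximate $w_0+\psi$ by weights in $\mathcal B$ and take a limit of the area measures of the corresponding minimizers. For general $\psi$, use compactness.

Put $b(\psi,\mu)=m(\psi)-\int\psi\,d\mu$. For $\vartheta>0$, minimize $b-\vartheta\|\mu\|_{-k}^2$ over $\mathcal S$. Let $b_*$ and $\mu_*$ be the values of $b$ and $\mu$ at a minimum point. Let $\psi_*\in H^k_0(B_2)$ represent the functional $-2\vartheta\langle\mu_*,\cdot\rangle_{-k}$. We take $\vartheta$ so small that $\|\psi_*\|_{H^k}\le\eta/2$.

For $(\psi,\mu)\in\mathcal S$, the minimum property and (3.4) at the minimum point give
$$\vartheta\|\mu-\mu_*\|_{-k}^2+\int\psi_*\,d(\mu_*-\mu)\ \le\ b(\psi,\mu)-b_*\ \le\ \int\psi\,d(\mu_*-\mu).$$
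Hence
$$\vartheta\|\mu-\mu_*\|_{-k}^2\le\int(\psi-\psi_*)\,d(\mu_*-\mu).\tag{3.5}$$
Taking $\psi=\psi_*$ shows that $(\psi_*,\mu_*)\in\mathcal S$. Translate the center of this pair to $0$, and let $v$ be its graph function.

*Step 2: the perturbation.* Let $g$ be as in Lemma 3.2. Since the normals span $\mathbb R^4$, (2.6) shows that there are $g^1,\dots,g^4\in C_c^\infty(\{1<|y|<2\})$ for which the vectors $\int_C\nabla g^i$ form a basis. So for each small $r$ there is $\tilde g=g+\sum_iO(\varepsilon)g^i$ with
$$\int\nabla\tilde g(y/r)\,d\mu_*(y)=0.\tag{3.6}$$
For small $t>0$ put $\psi=\psi_*+t\tilde g(\cdot/r)$. Choose $(\psi,\mu)\in\mathcal S$, with center $a$ and graph function $v'$, and let
$$V=|a|+\sup_{s\le-1}e^{\sigma s}|v'-v|.$$

By (3.5) and Lemma 3.3, $V\to0$ as $t\to0$ with everything else fixed. We may therefore assume $|a|\le r/4$. The perturbation is then supported in $B_{3r}(a)$, and Lemma 3.3 applies with $H=ctr^\sigma$.

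Let $\bar z=r^{-1}z_v(r\,\cdot)$, $\bar z'=r^{-1}z_{v'}(r\,\cdot)$ and $\bar Z=\bar z'-\bar z$. Then
$$\mathcal I:=r^{-3}\int\tilde g(y/r)\,d(\mu-\mu_*)=\int_C\Big(\tilde g\big(\tfrac ar+\bar z'\big)\mathcal J(D\bar z')-\tilde g(\bar z)\mathcal J(D\bar z)\Big).\tag{3.7}$$
By Lemma 2.6, the $C^1$ norm of $\bar Z$ on $\{\frac12\le|y|\le3\}$ is at most $cr^{-\sigma}(V+H)$. Thus $|\mathcal I|\le c(V+H)/r$. Now (3.5) gives
$$\mathcal I\le0\qquad\text{and}\qquad\vartheta\|\mu-\mu_*\|_{-k}^2\le ctr^2(V+H).$$
Inserting the second inequality in Lemma 3.3, we find
$$V+H\le ctr^\sigma+c_{k,\vartheta}\,tr^2.$$
Choose first $r\le\varepsilon$ with $c_{k,\vartheta}r^{2-\sigma}\le1$. Then choose $t\le r^2$ small enough for the preceding argument. We obtain
$$V\le ctr^\sigma,\tag{3.8}$$
with $c$ uniform along the sequence.

*Step 3: the limit.* Let $\varepsilon\to0$. By (3.8),
$$t^{-1}|v'-v|(\cdot,s+\log r)\le ce^{-\sigma s}$$
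on intervals exhausting $\mathbb R$. Also $|a|/t\to0$ and $|a|/r\to0$. Hence the difference of the two rescaled weights, divided by $t$, converges to $g$ in $C^2_{\rm loc}$. Linearizing, a subsequence of $\bar Z/t$ converges in $C^1_{\rm loc}$ to a solution $Z$ of (2.1), with $h=\partial_\nu g$ and $|Z|\le c|y|^\gamma$.

Expand (3.7) to first order in $a/r$ and $\bar Z$. The term linear in $a/r$ vanishes by (3.6). The remainder is $O(|a|^2/r^2+t^2)=o(t)$, because $t\le r^2$. By (2.6) and Lemma 3.2,
$$\lim\frac{\mathcal I}{t}=\int_C(\nabla g\cdot Z+g\operatorname{div}_CZ)=\int_C\partial_\nu g\ \nu\cdot Z>0.$$
This contradicts $\mathcal I\le0$. ∎

*Proof of Theorem 1.1.* By Proposition 2.7, tangent cones are unique, and $p+z_v$ is a parametrization of the required kind. It remains to exclude the non-simplex cones.

Give the space of minimal cones the Hausdorff distance between links. We claim that each non-simplex cone $C$ has a neighborhood $\mathcal U_C$ with the following property. If a $w$-minimal set $E$ has its tangent cone at $p$ in $\mathcal U_C$, then $E-p$ is a graph over $C$ on some $(-\infty,s_0]$, of norm at most $\varepsilon(C)$. Otherwise we could choose rescalings of such sets, with normalized weights tending to $1$, which converge to $C$ but are not such graphs on $[-1,1]$. This contradicts Lemma 2.5.

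Countably many of the $\mathcal U_C$ cover all non-simplex cones. Suppose that a minimizer for $w$ has a tangent cone in $\mathcal U_C$ at $p$. Then $w\in\mathcal B(C,\varepsilon(C),x_0,\rho,\ell)$ for some small rational $\rho$, some rational $x_0$ near $p$, and some rational $\ell$ near $w(p)$. By Proposition 3.4, the exceptional weights lie in a countable union of nowhere dense sets. ∎

## 4. Proof of Theorem 1.2

We use flat chains with coefficients in a finite abelian group $G$, giving every nonzero element norm one. Chains of finite mass are rectifiable, and Plateau's problem is solvable [Fle66]. Limits of minimizers with locally bounded mass are minimizers, and their mass measures converge.

Away from its boundary, a minimizer of the $w$-weighted mass has mass measure $\mathcal H^d$ restricted to its support. This support is $w$-minimal, since Lipschitz images of the chain are competitors.

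**Lemma 4.1.** *Let $E_j$ be the supports of $d$-dimensional chains without boundary in $B_1\subset\mathbb R^4$ which minimize the $w_j$-weighted mass there. Suppose that $w_j\to1$ in $C^1(B_1)$, and that $E_j$ converges in $B_1$ to a cone $C$ with vertex $0$. Let $\theta<\theta(C)$ be such that:*

- *$\theta$ exceeds the density of $C$ at every point other than $0$;*
- *$\theta$ exceeds the density of every $E_j$ at every point of $B_1$;*
- *$\theta$ is not the density of a $d$-dimensional minimal cone in $\mathbb R^4$.*

*Then there is an entire minimizing $d$-chain in $\mathbb R^4$ whose support is not a cone.*

*Proof.* For suitable $\Lambda_j\to0$, the function
$$\Theta_j(x,r)=e^{\Lambda_jr}r^{-d}\mathcal H^d(E_j\cap\overline B_r(x))$$
is upper semicontinuous, and nondecreasing in $r$. Let $r_j$ be the least $r$ such that $\Theta_j(x,r)\ge\theta$ for some $x\in\overline B_{1/2}$, and let $x_j$ be such a point. The second hypothesis and compactness give $r_j>0$. We have $r_j\to0$ because $\theta<\theta(C)$, and $x_j\to0$ by the first hypothesis and monotonicity.

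A subsequence of $(E_j-x_j)/r_j$ converges to the support $E$ of an entire minimizing chain. It satisfies $\mathcal H^d(E\cap\overline B_1)\ge\theta$, and $\mathcal H^d(E\cap B_r(x))\le\theta r^d$ for all $x$ and all $r<1$.

Suppose that $E$ is a cone, with any vertex. The second inequality bounds its density above by $\theta$. The first, together with monotonicity, bounds it below by $\theta$. This contradicts the third hypothesis. ∎

*Proof of Theorem 1.2.* The affirmative cases were recalled in the Introduction. A minimizing chain stays minimizing after multiplication by $\mathbb R^m$, by slicing, and after inclusion in a larger space, by projection. So it suffices to find non-conical entire minimizing chains of dimensions $3$ and $2$ in $\mathbb R^4$.

*Dimension three.* Let $K$ be the cone over the $2$-skeleton of $[-1,1]^4$. It divides the cube into eight pyramids, and it has least area among the interfaces of all partitions with the same boundary values [Bra91]. Label the pyramids by the elements of $G=\mathbb Z_8$. These interfaces are then the $G$-chains in the closed cube with a fixed boundary. Let $\mathcal C$ consist of their carriers, up to null sets.

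Let $\phi\ge0$ be smooth and bounded, with zero set $K$. For the weight $1+\phi/j$, every minimizer is carried by the part of $K$ in the cube, and has the full area of that part. By Theorem 1.1, we can choose $w_j$ very close to $1+\phi/j$ so that minimizers $E_j$ have only simplex singularities in the open cube and converge there to $K$.

Put $\alpha_0=\arccos(-1/3)$. The links of $S$ and $K$ consist of $10$ spherical triangles and $24$ spherical squares respectively, all with angles $\alpha_0$. Thus
$$\theta(T)=4\alpha_0\approx7.64,\qquad\theta(S)=\tfrac{10}3(3\alpha_0-\pi)\approx8.63,\qquad\theta(K)=8(4\alpha_0-2\pi)\approx10.87.$$
By Proposition 2.7, some $\theta\in(\theta(S),\theta(K))$ is not the density of a minimal cone. Lemma 4.1 applies.

*Dimension two.* Let $G=\mathbb Z_2\times\mathbb Z_2$. For $0<t\le\pi/2$, let $C_t$ be the sum of the planes $\mathbb R^2$ and $e^{it}\mathbb R^2$ in $\mathbb C^2$, with coefficients $(1,0)$ and $(0,1)$.

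The chain $C_{\pi/2}$ is minimizing. Indeed, a competitor in $B_1$ projects onto both unit discs, and the two projections have Jacobians with sum at most one. For small $t$, the chain $C_t$ is not minimizing, since one disc and a thin annulus have mass $\pi+O(t)$. So there is a least $t_*>0$ for which $C_{t_*}$ is minimizing.

Take $t_j\uparrow t_*$. Let $E_j$ be the support of a minimizer with the same boundary as $C_{t_j}\llcorner B_1$, and let $\Gamma_j$ be the union of the two boundary circles. Then $\mathcal H^2(E_j)<2\pi$.

A subsequential limit, continued by $C_{t_*}$ outside $B_1$, is an entire minimizer. If its support is not a cone, we are done. Otherwise its support is that of $C_{t_*}$, and $E_j$ converges in $B_1$ to the two planes.

All densities of $E_j$ in $B_1$ are less than $2\pi$. At $0$ this follows from monotonicity. At $p\ne0$ we argue as in [EWW02]. Minimality gives
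$$\int_{E_j}\operatorname{div}_{E_j}X\le\int_{\Gamma_j}|X^\perp|,$$
where $X^\perp$ is the component normal to $\Gamma_j$. Take $X=(y-p)/\max(|y-p|,\rho)^2$ and let $\rho\to0$. Twice the density at $p$ is then at most the length of the radial projection of $\Gamma_j$ from $p$. Each circle contributes at most $2\pi$, with equality only if $p$ lies in its disc. The two discs meet only at $0$, so the claim follows.

Finally, only finitely many numbers less than $2\pi$ are densities of two-dimensional minimal cones in $\mathbb R^4$. The link of such a cone consists of great circles and of geodesic arcs meeting in threes at $120^\circ$, with lengths bounded below [Dav09, Proposition 14.1]. Divide each of them into four equal parts. The link becomes a critical point of the total length, as a function of the vertices of one of finitely many graphs. The critical set is semialgebraic, so it has finitely many components, and the length is constant on each.

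Lemma 4.1 therefore applies with $\theta$ slightly less than $2\pi$. ∎

## Appendix

We prove Lemma 2.6 by the scaling method of [Sim97], and Proposition 2.7 by the method of [Sim83].

**Lemma A.** *Let $u\in C^{1,\alpha}$ be supported in $\Sigma\times[-3,3]$, with $u(\cdot,s)\in\mathcal X$, and put $Z=e^s\Pi u$. Suppose that*
$$q(Z,\varphi)=\int_C(G\cdot D\varphi+G_0\cdot\varphi)$$
*for all test fields. Then $\|u\|_{1,\alpha}\le c(\|G\|_\alpha+\|G_0\|_0+\|u\|_1)$.*

*Proof.* Otherwise there are $u_j$ of norm one for which the right side tends to $0$. By (2.3), there are points $y_j,y_j'$ in one closed face at which the Hölder quotient of $\nu\cdot DZ_j$ is bounded below. Their distance $\rho_j$ tends to $0$.

Pass to a subsequence. Choose $b_j$ at distance $O(\rho_j)$ from $y_j$, in the lowest-dimensional stratum for which this is possible. Work in a chart from Lemma 2.3. There the equation reads
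$$\int S_j\cdot D\varphi=\int G_{0,j}\cdot\varphi,\qquad S_j=\mathbb A\,DZ_j-G_j,$$
with $\mathbb A$ of class $C^\beta$ on each closed face. Blowing up at $b_j$ with $j$ fixed shows that the facewise constant tensor $S_j(b_j)$ is divergence-free near $b_j$. We may therefore subtract it from $S_j$.

Subtract from $Z_j$ its facewise $1$-jet at $b_j$, which is continuous across the junctions. Rescale by $\rho_j$ and divide by $\rho_j^{1+\alpha}$. Since $\alpha<\beta$, the contributions of $G_j$, of $G_{0,j}$ and of the oscillation of $\mathbb A$ tend to $0$.

In the limit we get a solution $\tilde Z$ of (2.1) with $h=0$ on $P$, $Y$ or $T$. It satisfies $|\tilde Z|\le c|y|^{1+\alpha}$, and $\nu\cdot D\tilde Z$ is nonconstant on some face. Since $1+\alpha$ is admissible, this contradicts Lemma 2.4. ∎

*Proof of Lemma 2.6.* Put $u=v'-v$, and let $0\le\delta'<\delta$. Take a cutoff $\chi(s)$ equal to one on a given subinterval of $J_\delta$ of length at most one, and supported within $\delta-\delta'$ of it. Rescale this subinterval to lie near $s=0$.

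Subtract the two equations (2.4), test with $\chi\varphi$, and use (2.5). Then $\chi u$ satisfies the hypothesis of Lemma A with
$$\|G\|_\alpha+\|G_0\|_0\le c\varepsilon_0\|\chi u\|_{1,\alpha}+c(\delta-\delta')^{-2}\big(\|u\|_{1,J_{\delta'}}+\|w'-w\|_J\big).$$
For small $\varepsilon_0$ the first term is absorbed. Interpolate $\|u\|_1$ between $\|u\|_{1,\alpha}$ and $\|u\|_0$, and apply the absorption lemma. ∎

For small $v\in\mathcal X$, independent of $s$, let $\mathcal E(v)$ be the area of $z_v(\Sigma)$. Let $F(v)$ be the functional
$$\varphi\mapsto\int_C\mathcal J'(Dz_v)\cdot D\varphi$$
on test fields supported in $\{-1<\log|y|<1\}$. It belongs to the Banach space $\mathcal Y$ of functionals $\int(G\cdot D\varphi+G_0\cdot\varphi)$, normed by $\inf(\|G\|_\alpha+\|G_0\|_0)$. Both $\mathcal E$ and $F$ are analytic, and $F(0)=0$.

**Lemma B.** *There is $\varkappa\in(0,\frac12]$ such that $|\mathcal E(v)-\mathcal E(0)|^{1-\varkappa}\le c\|F(v)\|_{\mathcal Y}$ for all small $v\in\mathcal X$.*

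*Proof.* Test $F(v)$ with $\chi(|y|)\,\partial_\tau z_{v+\tau u}|_{\tau=0}$. This field is tangent to the spheres, so the result is $D\mathcal E(v)[u]\int\chi r^2\,dr$. Hence $\|D\mathcal E(v)\|\le c\|F(v)\|$.

Lemma A, applied with a cutoff, gives $\|u\|_{1,\alpha}\le c(\|F'(0)u\|+\|u\|_1)$. So $F'(0)$ has a finite-dimensional kernel $\mathcal X_0$, and is bounded below on a closed complement $\mathcal X_1$.

The Hölder spaces $C^{1,\alpha}(\mathbb R^m)$ are isomorphic to $\ell^\infty$ [Mey92, Chapter 6]. Using charts and the projections $1-R_I$, we see that $\mathcal X$, and hence $\mathcal X_1$, is isomorphic to a complemented subspace of $\ell^\infty$. The Hahn–Banach theorem, applied in each coordinate, then gives a bounded operator $\Lambda:\mathcal Y\to\mathcal X_1$ with $\Lambda F'(0)=\mathrm{id}$ on $\mathcal X_1$.

By the implicit function theorem there is an analytic map $\zeta$, from a neighborhood of $0$ in $\mathcal X_0$ to $\mathcal X_1$, with $\Lambda F(\xi+\zeta(\xi))=0$. Let $\xi$ be the $\mathcal X_0$-component of $v$, and put $\bar v=\xi+\zeta(\xi)$. Then $\|v-\bar v\|\le c\|F(v)\|$, so $\|F\|\le c\|F(v)\|$ on the segment from $v$ to $\bar v$. Consequently
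$$|\mathcal E(v)-\mathcal E(\bar v)|\le c\|F(v)\|^2,\qquad|\nabla_\xi\,\mathcal E(\xi+\zeta(\xi))|\le c\|F(v)\|.$$
Apply the Łojasiewicz gradient inequality to the analytic function $\xi\mapsto\mathcal E(\xi+\zeta(\xi))$ on $\mathcal X_0$. ∎

*Proof of Proposition 2.7.* By Lemma 2.5, a minimal cone near $C$ is the graph of some small $v\in\mathcal X$ with $F(v)=0$. By Lemma B it has the same density as $C$. The density is thus locally constant on a separable space, so it takes countably many values.

For the first assertion, normalize $w(0)=1$ and write $r=e^s$. By the monotonicity formula, for a suitable $\Lambda_0$ the function
$$\Phi(s)=e^{\Lambda_0r}r^{-3}\mathcal H^3(E\cap B_r)-\theta(C)+r$$
is increasing and tends to $0$ as $s\to-\infty$. Moreover
$$\Delta(s):=\Phi(s+3)-\Phi(s-3)\ \ge\ r+\int_{E\cap\{|\log|y|-s|<3\}}\frac{|y^\perp|^2}{|y|^5}.$$
Fix a small $\varepsilon$. Call a very negative $s$ *good* if $E$ is a graph over $[s-3,s+3]$ of norm at most $\varepsilon$. Constants may now depend on $w$.

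Let $s$ be good. Apply Lemma 2.6 to $v$ and its translates in $s$, and pass to the limit in the difference quotients. For compact $J\subset(s-3,s+3)$ we get
$$\|\partial_sv\|_{1,\alpha,J_\delta}\le c\delta^{-n_0}(\|\partial_sv\|_{0,J}+r).$$
Since $\partial_sz_v$ is tangent to $E$, we have $|y^\perp|/|y|=|\tilde\nu\cdot\partial_sv|$, where $\tilde\nu=\nu+O(\varepsilon)$ in $C^\alpha$. By (2.3), $\|\partial_sv\|_0\le c\|\tilde\nu\cdot\partial_sv\|_0$. Interpolate the last norm between $C^\alpha$ and $L^2$, and apply the absorption lemma. This gives
$$\|\partial_sv\|_{1,\alpha,[s-1,s+1]}\le c\Delta(s)^{1/2}.$$

Comparing (2.4) with the definition of $F$ now yields $\|F(v(\cdot,s))\|\le c\Delta(s)^{1/2}$. The first variation formula gives
$$3\mathcal H^3(E\cap B_r)\le r\mathcal H^2(E\cap\partial B_r)+cr^4,$$
so $\Phi(s)\le\frac13(\mathcal E(v(\cdot,s))-\mathcal E(0))+cr$. By Lemma B and the inequality $\Phi(s+3)\le\Phi(s)+\Delta(s)$, we have $\Phi(s+3)^{1-\varkappa}\le c\Delta(s)^{1/2}$. Therefore
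$$\|\partial_sv\|_{1,\alpha,[s-1,s+1]}\le c\,\frac{\Delta(s)}{\Phi(s+3)^{1-\varkappa}}\le c\big(\Phi(s+3)^\varkappa-\Phi(s-3)^\varkappa\big).\tag{A.1}$$

Take $s_j\to-\infty$ with $e^{-s_j}E\to C$. By Lemma 2.5, $s_j$ is good for large $j$, and $\|v(\cdot,s_j)\|_{1,\alpha}\to0$. Suppose that $s_j,s_j-1,\dots,s_j-i$ are all good. Summing (A.1) gives
$$\|v\|_{1,\alpha,[s_j-i-1,s_j]}\le c\|v(\cdot,s_j)\|_{1,\alpha}+c\Phi(s_j+3)^\varkappa,\tag{A.2}$$
and the right side tends to $0$ as $j\to\infty$.

Suppose that, for infinitely many $j$, there is a first value $s_j'=s_j-i_j$ which is not good. A subsequence of $e^{-s_j'}E$ converges to a cone. By (A.2) this cone agrees with $C$ on an annulus, so it equals $C$. Then $s_j'$ is good by Lemma 2.5, a contradiction. So, for large $j$, (A.2) holds for every $i$. This proves the proposition. ∎

## References

[All72] W. K. Allard, *On the first variation of a varifold*, Ann. of Math. 95 (1972).

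[Alm76] F. J. Almgren, *Existence and regularity almost everywhere of solutions to elliptic variational problems with constraints*, Mem. Amer. Math. Soc. 165 (1976).

[BDG69] E. Bombieri, E. De Giorgi, E. Giusti, *Minimal cones and the Bernstein problem*, Invent. Math. 7 (1969).

[Bra91] K. A. Brakke, *Minimal cones on hypercubes*, J. Geom. Anal. 1 (1991).

[CES22] M. Colombo, N. Edelen, L. Spolaor, *The singular set of minimal surfaces near polyhedral cones*, J. Differential Geom. 120 (2022); numbering as in arXiv:1709.09957.

[CL26] M. Caselli, Z. Lihn, *Tetrahedral points and classification of Almgren-minimizing sets in $\mathbb R^3$*, arXiv:2610.24362.

[CLW24] A. Carlotto, Y. Li, Z. Wang, *Non-persistence of strongly isolated singularities, and geometric applications*, arXiv:2411.12677.

[Dav09] G. David, *Hölder regularity of two-dimensional almost-minimal sets in $\mathbb R^n$*, Ann. Fac. Sci. Toulouse Math. 18 (2009).

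[EWW02] T. Ekholm, B. White, D. Wienholtz, *Embeddedness of minimal surfaces with total boundary curvature at most $4\pi$*, Ann. of Math. 155 (2002).

[Fle66] W. H. Fleming, *Flat chains over a finite coefficient group*, Trans. Amer. Math. Soc. 121 (1966).

[HMRR02] M. Hutchings, F. Morgan, M. Ritoré, A. Ros, *Proof of the double bubble conjecture*, Ann. of Math. 155 (2002).

[HS85] R. Hardt, L. Simon, *Area minimizing hypersurfaces with isolated singularities*, J. Reine Angew. Math. 362 (1985).

[KNS78] D. Kinderlehrer, L. Nirenberg, J. Spruck, *Regularity in elliptic free boundary problems I*, J. Analyse Math. 34 (1978).

[Lia14] X. Liang, *Global regularity for minimal sets near a $\mathbb T$-set and counterexamples*, Rev. Mat. Iberoam. 30 (2014).

[Lia16] X. Liang, *Global regularity for minimal sets near a union of two planes*, Ann. Inst. Fourier 66 (2016).

[LM94] G. Lawlor, F. Morgan, *Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms*, Pacific J. Math. 166 (1994).

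[LW22] Y. Li, Z. Wang, *Minimal hypersurfaces for generic metrics in dimension 8*, arXiv:2205.01047.

[Mey92] Y. Meyer, *Wavelets and Operators*, Cambridge University Press, 1992.

[MNP25] K. Marshall-Stevens, G. Niu, D. Parise, *Generic regularity of isoperimetric regions in dimension eight*, arXiv:2511.03795.

[Sim83] L. Simon, *Asymptotics for a class of non-linear evolution equations, with applications to geometric problems*, Ann. of Math. 118 (1983).

[Sim93] L. Simon, *Cylindrical tangent cones and the singular set of minimal submanifolds*, J. Differential Geom. 38 (1993).

[Sim97] L. Simon, *Schauder estimates by scaling*, Calc. Var. Partial Differential Equations 5 (1997).

[SM96] J. M. Sullivan, F. Morgan (eds.), *Open problems in soap bubble geometry*, Internat. J. Math. 7 (1996).

[Sma93] N. Smale, *Generic regularity of homologically area minimizing hypersurfaces in eight dimensional manifolds*, Comm. Anal. Geom. 1 (1993).

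[Tay76] J. E. Taylor, *The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces*, Ann. of Math. 103 (1976).

[Val24] Á. Valfells, *Minimal piecewise linear cones in $\mathbb R^4$*, Math. Scand. (2024), doi:10.7146/math.scand.a-140336.

[Wan22] G. Wang, *Generalized Bernstein theorem for stable minimal Plateau surfaces*, arXiv:2210.11500.
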